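\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\dv}{\operatorname{div}}

\begin{document}

\title[Energy bounds for arbitrary conformal infinity]{On the energy of asymptotically locally hyperbolic three-manifolds with arbitrary conformal infinity}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{abstract}
We show that the energy of an asymptotically locally hyperbolic three-manifold with scalar curvature at least $-6$ is bounded from below in terms of the conformal infinity and the lapse function alone. The genus of the conformal infinity and the topology of the interior are arbitrary. The bound follows from a local inequality for the mass aspect. We also prove the sharp Penrose inequality for a conformal infinity and a horizon of the same genus $\gamma \geq 2$, as conjectured by Gibbons and by Chru\'sciel-Simon. The proofs use the level set method of Stern and Hirsch-Kazaras-Khuri.
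\end{abstract}
\maketitle

\section{Introduction}

Let $(M,g)$ be a connected, orientable Riemannian three-manifold, possibly with compact boundary. We call $(M,g)$ \emph{asymptotically locally hyperbolic} if the complement of a compact set is a finite union of ends $N \times (0,x_0)$, where $N$ is a closed connected surface and
\[g = x^{-2} \, (dx^2 + h_x), \qquad h_x = h + x^2 \, h_2 + x^3 \, h_3 + O(x^4), \qquad \tr_h h_2 = -K_h.\]
Here $h_x$, $x \in [0,x_0)$, is a smooth family of metrics on $N$, and $K_h$ is the Gauss curvature of $h$. The condition on $h_2$ is equivalent to $R_g+6 = O(x^3)$. We fix one end and refer to $(N,h)$ as its conformal infinity. The \emph{mass aspect} is the function $\Theta = \frac{3}{2} \tr_h h_3$. The level sets of $x$ have mean curvature
\begin{equation}
\label{expansion.of.H}
H = 2 + K_h \, x^2 - \Theta \, x^3 + O(x^4).
\end{equation}
For a function $V$ on $N$, we put
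\[E(V) = \frac{1}{8\pi} \int_N V \, \Theta \, dA_h.\]
If $V>0$, this is the energy of the time-symmetric initial data set $(M,g)$ with respect to the static boundary metric $-V^2 \, dt^2 + h$ (see \cite{Balasubramanian-Kraus}). The mean curvature of $\partial M$ is always computed with respect to the outward normal.

\begin{theorem}
\label{lower.bound}
Let $(M,g)$ be an asymptotically locally hyperbolic three-manifold with $R_g \geq -6$ whose boundary is empty or has nonnegative mean curvature. Let $V$ be a positive smooth function on $N$, and choose $\rho>0$ so that
\[\text{\rm inj}(N,h) \geq \rho, \qquad |K_h| \leq \rho^{-2}, \qquad |\nabla^2 \log V|_h \leq \rho^{-2}.\]
Then
\[E(V) \geq -C \, \rho^{-3} \int_N V \, dA_h,\]
where $C$ is a universal constant.
\end{theorem}

Thus, the energy is bounded from below for every static conformal boundary. The Horowitz-Myers metrics \cite{Horowitz-Myers} on a square torus show that the factor $\rho^{-3}$ is optimal. We deduce Theorem \ref{lower.bound} from an inequality which involves only a disk in $N$.

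\begin{definition}
A function $V$ on a surface is a \emph{bump function} if there is a smooth closed disk $D$ such that $V=0$ outside $D$ and $V = v^4$ on $D$. Here $v$ is a smooth function on $D$ which vanishes on $\partial D$, is positive in the interior, and has exactly one critical point in $D$.
\end{definition}

\begin{theorem}
\label{local.inequality}
Let $(M,g)$ be as in Theorem \ref{lower.bound}. Let $V$ be a bump function on $N$ such that $-\Delta_h \log V > \max \{K_h,0\}$ in the interior of its support $D$. Then
\[E(V) \geq -\frac{1}{12\pi} \int_D V \, (-\Delta_h \log V - K_h)^{\frac{3}{2}} \, dA_h.\]
\end{theorem}

The integral on the right is the integral of $|K|^{\frac{3}{2}}$ for the metric $V^{-2} h$. Theorem \ref{local.inequality} may be compared with the quantum energy inequalities of Fewster and Hollands \cite{Fewster-Hollands} in two-dimensional conformal field theory.

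If the conformal infinity is hyperbolic and there is a horizon of the same genus, we obtain the sharp bound.

\begin{theorem}
\label{penrose}
Let $(M,g)$ be as in Theorem \ref{lower.bound}, and suppose that $K_h=-1$. Assume that $M$ is diffeomorphic to $N \times [0,\infty)$ with finitely many (possibly no) open balls removed from its interior. Put $S = N \times \{0\}$, and let $A$ be the infimum of the areas of all Lipschitz cycles relative to $\partial M \setminus S$ which are homologous to $S$. Then
\[E(1) \geq \frac{|N|}{8\pi} \, (r^3-r), \qquad \text{where} \quad r = \max \Big \{ \sqrt{\frac{A}{|N|}},\frac{1}{\sqrt{3}} \Big \}.\]
In particular, $E(1) \geq -\frac{|N|}{12\sqrt{3} \, \pi}$.
\end{theorem}

Equality holds for the Kottler metrics. Suppose that $\partial M$ is an outermost minimal surface and has a component $S$ of the same genus as $N$, and that $M$ has one end. Then the topological assumption holds by the work of Meeks-Simon-Yau \cite{Meeks-Simon-Yau} (see \cite{Lee-Neves}), we have $A=|S|$, and the stability inequality gives $A \geq \frac{1}{3} |N|$. In this case, Theorem \ref{penrose} is the inequality conjectured by Gibbons \cite{Gibbons} and Chru\'sciel-Simon \cite{Chrusciel-Simon}.

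For asymptotically flat initial data, the positive energy theorem goes back to Schoen-Yau \cite{Schoen-Yau} and Witten \cite{Witten}. Eichmair \cite{Eichmair} extended the Jang equation argument up to dimension $7$, and Brendle and Wang \cite{Brendle-Wang1},\cite{Brendle-Wang2} removed the restriction on the dimension. Hirsch-Khuri-Lesourd-Zhang \cite{HKLZ} then treated hyperboloidal data, whose conformal infinity is a round sphere. For other conformal infinities the energy can be negative, and the basic question is whether it is bounded from below at all. In dimension $3$, Wang \cite{Wang} and Chru\'sciel-Herzlich \cite{Chrusciel-Herzlich} proved $E(V) \geq 0$ when $N$ is a round sphere and $V$ is a positive affine function. Brendle and Hung \cite{Brendle-Hung} proved the sharp bound for $E(1)$ on a flat torus, which had been conjectured by Horowitz and Myers \cite{Horowitz-Myers}. See also \cite{Alaee-Hung-Khuri} and \cite{Chrusciel-Wutte}. In higher genus, Chru\'sciel-Delay-Wutte \cite{Chrusciel-Delay-Wutte} constructed examples without boundary which have negative energy. To our knowledge, no lower bound for the energy was known in higher genus, nor for a general lapse function on the sphere.

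Lee and Neves \cite{Lee-Neves} proved the analogue of Theorem \ref{penrose} with the average of $\Theta$ replaced by $\sup \Theta$, assuming that $\sup \Theta \leq 0$. They use inverse mean curvature flow, which in general does not converge well enough to detect the energy (cf. \cite{Neves}). The Penrose inequality for a spherical conformal infinity is the subject of the recent preprint \cite{OpenAI}.

Our proofs rely on Stern's integral formula \cite{Stern} and on the spacetime harmonic functions of Hirsch-Kazaras-Khuri \cite{Hirsch-Kazaras-Khuri}, which were applied to hyperbolic ends in \cite{BHKKZ} and \cite{Alaee-Hung-Khuri}. For Theorem \ref{local.inequality}, we solve $\Delta u = 3 \, |\nabla u|$ with boundary values supported in a disk. The level sets then have Euler characteristic at most $1$, whatever the topology of $M$. The resulting boundary integral involves the normal derivative of $u$, which depends on the interior geometry. The main new ingredient is a correction term in the Bochner formula, which makes it possible to eliminate this unknown by a pointwise maximization. For Theorem \ref{penrose}, we introduce a monotone quantity adapted to the Kottler metrics, in the spirit of \cite{Agostiniani-Mazzieri-Oronzio} and \cite{HKKZ}.

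The results apply to every maximal initial data set satisfying the dominant energy condition with cosmological constant $-3$, since these have $R_g \geq -6$. We do not treat non-maximal data, higher dimensions, or the equality case of Theorem \ref{penrose}.

\section{Proof of Theorem \ref{local.inequality}}

\subsection{An inequality for compact manifolds with boundary} Theorem \ref{local.inequality} is a limiting case of the following statement. Here $K$, $\nabla$, and $\Delta$ refer to the induced metric on the boundary.

\begin{proposition}
\label{quasi.local}
Let $\Omega$ be a compact, connected, orientable three-manifold with $R \geq -6$ whose boundary has mean curvature $H \geq 0$. Let $f$ be a bump function on $\partial \Omega$ with support $D$. In the interior of $D$, put
\[a = |\nabla \log f|^2, \qquad b = -\Delta \log f, \qquad y = H-2,\]
and assume that $|y| \leq \frac{1}{10}$ and $b \geq \max \{y,0\}$. Then
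\[\int_D f \, (y-K) \leq \frac{2}{3} \int_D f \, (b-y)^{\frac{3}{2}} + C \int_D f \, (a^2+b^2+y^2),\]
where $C$ is a universal constant.
\end{proposition}

All the integrands are bounded, because $f = v^4$ while $a$ and $b$ are $O(v^{-2})$. Let $\Sigma$ be the component of $\partial \Omega$ which contains $D$.

We may assume that every closed, connected, orientable surface in the interior of $\Omega$ separates $\Omega$. Indeed, if one does not, we minimize area in its homology class. As $H \geq 0$, the minimizer consists of closed embedded minimal surfaces, each of which is a boundary component or lies in the interior. One of them has nonzero intersection number with a closed loop. This surface lies in the interior and does not separate, and we cut $\Omega$ along it. The assumptions of Proposition \ref{quasi.local} are preserved, and the process stops after at most $b_1(\Omega)$ steps.

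\subsection{A boundary value problem} We denote by $n$ the outward unit normal to $\partial \Omega$, and by $S_1,\hdots,S_l$ the components of $\partial \Omega \setminus \Sigma$. The choice of boundary values on the $S_i$ is taken from \cite{Hirsch-Kazaras-Khuri}.

\begin{lemma}
\label{existence.of.u}
There is a function $u \in W^{3,4}(\Omega)$ with $\Delta u = 3 \, |\nabla u|$, $0 \leq u \leq \max f$, and $u=f$ on $\Sigma$, which has the following property. On each $S_i$, the function $u$ is constant, $\partial_n u \leq 0$, and $\partial_n u$ vanishes somewhere.
\end{lemma}

\textbf{Proof.}
For $c \in [0,\max f]^l$, consider the Dirichlet problem with $u=f$ on $\Sigma$ and $u=c_i$ on $S_i$. A solution, or the difference of two solutions, satisfies a linear equation $\Delta \phi = \langle X,\nabla \phi \rangle$ with $|X| \leq 3$. Hence the maximum principle and Hopf's lemma apply. Since the right hand side grows linearly in the gradient, $W^{2,p}$-estimates and the Leray-Schauder theorem give a unique solution $u_c$, which depends continuously on $c$ in $C^1(\Omega)$. As $|\nabla u_c|$ is Lipschitz and $f \in C^{3,1}$, we have $u_c \in W^{3,4}(\Omega)$.

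The set of all $c$ such that $\partial_n u_c \leq 0$ on every $S_i$ is compact and contains $0$. Choose $c$ in this set so that $\sum_i c_i$ is maximal. By Hopf's lemma, $c_i < \max f$. If $\partial_n u_c < 0$ everywhere on some $S_i$, we increase $c_i$ slightly. This increases $u_c$, and therefore does not increase $\partial_n u_c$ on $S_j$ for $j \neq i$. This contradicts the choice of $c$, and the lemma follows. \\

We write $w = |\nabla u|$ and $\Sigma_t = u^{-1}(t)$. A number $t$ is called \emph{regular} if it is a regular value both of $u$ and of $u|_{\partial \Omega}$.

\begin{lemma}
\label{euler.characteristic}
If $t \in (0,\max f)$ is regular, then $\chi(\Sigma_t) \leq 1$.
\end{lemma}

\textbf{Proof.}
The boundary of $\Sigma_t$ is the circle $\{f=t\}$. So it is enough to rule out closed components. A closed component would cut off a region $\Omega'$ which is disjoint from $\Sigma$. The function $u$ is not constant on $\Omega'$, so its maximum or its minimum on $\Omega'$ differs from $t$. This extremum is attained on some $S_i$. By Hopf's lemma, $\partial_n u$ has no zero on $S_i$, contrary to Lemma \ref{existence.of.u}. \\

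\subsection{A correction term in the Bochner formula} Let
\[F(\zeta) = \frac{1}{3} \, \zeta^3 + \frac{1}{2} \, \zeta^4, \qquad \zeta = \Big ( 1 - \frac{u}{w} \Big )_+ \in [0,1].\]
On $[0,1]$ we have $0 \leq F \leq \frac{5}{6}$ and $0 \leq F' \leq 3$. The vector field $F(\zeta) \, \nabla u$, extended by zero to $\{w=0\}$, is a Lipschitz function of $u$ and $\nabla u$. We define
\[Z = \nabla w - \nabla u - F(\zeta) \, \nabla u.\]

\begin{lemma}
\label{div.Z}
Near a regular level set, $\dv Z \geq -K_t \, w$, where $K_t$ denotes the Gauss curvature of the level sets.
\end{lemma}

\textbf{Proof.}
The tensor $T = \nabla^2 u - w \, g$ is trace-free. Hence $\tau = T(\nu,\nu)$, where $\nu = w^{-1} \nabla u$, satisfies $|T|^2 \geq \frac{3}{2} \tau^2$. Since $|\nabla^2 u|^2 - (\Delta u)^2 = |T|^2 - 6w^2$, the identity (\ref{bochner}) gives
\[\dv(\nabla w - \nabla u) = \frac{|T|^2}{2w} + \Big ( \frac{R+6}{2} - K_t \Big ) \, w \geq \frac{3\tau^2}{4w} - K_t \, w.\]
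We have $\partial_\nu w = w+\tau$. Where $\zeta>0$, this implies $w \, \partial_\nu \zeta = -\zeta w + (1-\zeta) \tau$. Therefore,
\begin{align*}
\dv(F(\zeta) \, \nabla u)
&= (3F - \zeta F') \, w + (1-\zeta) \, F' \, \tau \\
&= -\frac{1}{2} \, \zeta^4 \, w + \zeta^2 \, (1-\zeta)(1+2\zeta) \, \tau \\
&\leq -\frac{1}{2} \, \zeta^4 \, w + \frac{9}{8} \, \zeta^2 \, |\tau| \leq \frac{3\tau^2}{4w}.
\end{align*}
Where $\zeta=0$, this divergence vanishes. Subtracting the two inequalities proves the lemma. \\

\subsection{The boundary integral} Along $\partial \Omega$, we put $p = \partial_n u$ and denote by $s$ the norm of the tangential gradient of $u$, so that $w^2=p^2+s^2$. On $D$, let
\[q = \frac{w+p}{2}.\]
At the maximum point of $f$, Hopf's lemma gives $p>0$. At every other interior point of $D$, we have $s>0$. Thus $q>0$ in the interior of $D$, and
\begin{equation}
\label{w.and.p}
w = q + \frac{s^2}{4q}, \qquad p = q - \frac{s^2}{4q}, \qquad q \geq \frac{s^2}{4w}.
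\end{equation}
We put $\lambda = q/f$ and
\begin{align*}
B_1 &= b \, \log \lambda - y \, (\lambda-1) - F(\zeta) \, \lambda, \\
B_2 &= a \, \Big ( 1 - \frac{1}{\lambda} - \log \lambda + \frac{F(\zeta)-y}{4\lambda} \Big ).
\end{align*}

\begin{proposition}
\label{boundary.inequality}
We have $\int_D f \, (y-K) \leq \int_D f \, (B_1+B_2)$.
\end{proposition}

\textbf{Proof.}
Let $\kappa$ be the geodesic curvature of $\partial \Sigma_t$ in $\Sigma_t$. By Lemma \ref{euler.characteristic} and the Gauss-Bonnet theorem, $-\int_{\Sigma_t} K_t \geq \int_{\partial \Sigma_t} \kappa - 2\pi$ for regular $t$. Proposition \ref{integral.formula}, Lemma \ref{div.Z}, and the coarea formula now give
\begin{equation}
\label{step.1}
\int_{\partial \Omega \cap \{w>0\}} \langle Z,n \rangle \geq \int_D \kappa \, s - 2\pi \, \max f.
\end{equation}
On $\partial \Omega \setminus D$, the function $u$ is locally constant and $p \leq 0$. There, Proposition \ref{boundary.identity} gives $\langle Z,n \rangle = (2-F) \, p - Hw \leq 0$.

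On $D$, let $e = s^{-1} \nabla f$. Since $s^2 = (w+p)(w-p)$, we have
\[\frac{s \, \nabla_e p - p \, \nabla_e s}{w} = \langle \nabla f,\nabla \log q \rangle - \nabla_e s.\]
Hence, Proposition \ref{boundary.identity} gives
\begin{equation}
\label{step.2}
\langle Z,n \rangle - \kappa \, s = 2p - Hw - F \, p + \langle \nabla f,\nabla \log q \rangle - \nabla_e s.
\end{equation}
The boundary of the disk $\{f \geq t\}$ has geodesic curvature $k = s^{-1} (\nabla_e s - \Delta f)$. Applying the Gauss-Bonnet theorem to these disks and integrating over $t$, we find
\begin{equation}
\label{step.3}
2\pi \, \max f = \int_D (K f + k s) = \int_D (K f + \nabla_e s).
\end{equation}
Combining (\ref{step.1}), (\ref{step.2}), and (\ref{step.3}), we arrive at
\begin{equation}
\label{step.4}
\int_D \big ( 2p - Hw - F \, p + K f + \langle \nabla f,\nabla \log q \rangle \big ) \geq 0.
\end{equation}
By (\ref{w.and.p}), $\log \lambda = O(|\log v|)$ near $\partial D$. We may therefore integrate by parts. Using $-\Delta f = (b-a) f$, we obtain
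\[\int_D \langle \nabla f,\nabla \log q \rangle = \int_D f \, \big ( a + (b-a) \, \log \lambda \big ).\]
Moreover, (\ref{w.and.p}) implies
\[\frac{2p-Hw-F \, p}{f} = -y \, \lambda - \frac{(4+y) \, a}{4\lambda} - F \, \lambda + \frac{F \, a}{4\lambda}.\]
With these substitutions, (\ref{step.4}) becomes $\int_D f \, (K-y+B_1+B_2) \geq 0$, which is the assertion. \\

\subsection{Eliminating the normal derivative} We now bound $B_1$ and $B_2$ independently of $\lambda$. Let $\zeta_0 = (1-\lambda^{-1})_+$. Since $w/f = \lambda + \frac{a}{4\lambda}$, we have
\begin{equation}
\label{zeta}
\zeta_0 \leq \zeta \leq \zeta_0 + \frac{a}{4\lambda}.
\end{equation}

\begin{lemma}
\label{B.1}
We have $B_1 \leq \frac{2}{3} \, (b-y)^{\frac{3}{2}} + C \, (b^2+y^2)$.
\end{lemma}

\textbf{Proof.}
Put $c = b-y \geq 0$ and $z = \lambda-1$. As $b \geq 0$, we have $b \log \lambda \leq bz$. If $z \leq 0$, then $B_1 \leq cz \leq 0$. If $z>0$, then (\ref{zeta}) gives $F(\zeta) \, \lambda \geq \frac{1}{3} z^3 (1+z)^{-2}$.

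Suppose that $0 < z \leq 4$. Then $B_1 \leq cz - \frac{1}{3} z^3 (1+z)^{-2}$. This is negative unless $z^2 \leq 75c$, and in that case
\[B_1 \leq cz - \frac{1}{3} \, z^3 + \frac{2}{3} \, z^4 \leq \frac{2}{3} \, c^{\frac{3}{2}} + C \, c^2.\]
Finally, if $z>4$, then $F(\zeta) \, \lambda \geq \frac{z}{5}$, and so $B_1 \leq b \sqrt{z} - \frac{z}{10} \leq \frac{5}{2} \, b^2$. \\

\begin{lemma}
\label{B.2}
We have $B_2 \leq C \, (a^2+y^2)$.
\end{lemma}

\textbf{Proof.}
Note that $F-y \leq 1$. If $\lambda \leq \frac{1}{10}$, then $1 - \log \lambda - \frac{3}{4\lambda} < 0$, and hence $B_2 \leq 0$. If $\lambda \geq \frac{1}{10}$, then (\ref{zeta}) gives $F(\zeta) \leq F(\zeta_0) + Ca$. In addition,
\[1 - \frac{1}{\lambda} - \log \lambda \leq -\frac{1}{2} \, \zeta_0^2 \leq -\frac{F(\zeta_0)}{4\lambda}.\]
Therefore $B_2 \leq C a \, (a+|y|)$. \\

Proposition \ref{quasi.local} follows from Proposition \ref{boundary.inequality} and Lemmas \ref{B.1} and \ref{B.2}.

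\subsection{Passing to the limit} Let $(M,g)$ and $V = v^4$ be as in Theorem \ref{local.inequality}. We obtain $\Omega$ by removing the set $\{x<\varepsilon\}$ from each end, and we take $f=V$. The induced metric on $N \times \{\varepsilon\}$ is $\varepsilon^{-2} (h+O(\varepsilon^2))$. Together with (\ref{expansion.of.H}), this gives
\begin{align*}
&K = \varepsilon^2 K_h + O(\varepsilon^4), && y = \varepsilon^2 K_h - \varepsilon^3 \Theta + O(\varepsilon^4), \\
&a = O(\varepsilon^2 v^{-2}), && b = -\varepsilon^2 \Delta_h \log V + O(\varepsilon^4 v^{-2}).
\end{align*}
Since $dv \neq 0$ on $\partial D$, our assumption implies $-\Delta_h \log V - \max\{K_h,0\} \geq c \, v^{-2}$ for some $c>0$. Hence Proposition \ref{quasi.local} applies if $\varepsilon$ is small. The area element is $\varepsilon^{-2} (1+O(\varepsilon^2)) \, dA_h$, and $f \, (a^2+b^2+y^2) = O(\varepsilon^4)$. Dividing by $\varepsilon$ and letting $\varepsilon \to 0$, we conclude that
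\[-\int_N V \, \Theta \, dA_h \leq \frac{2}{3} \int_D V \, (-\Delta_h \log V - K_h)^{\frac{3}{2}} \, dA_h.\]
Theorem \ref{local.inequality} is proved.

\section{Proof of Theorem \ref{lower.bound}}

We write $V$ as an integral of bump functions. In this section, all quantities refer to $h$, and all constants are universal. Let $r = \theta \rho$, where $\theta>0$ is a small universal constant. For $z \in N$, let $d_z$ be the distance from $z$, and define
\[\varphi_z = (r^2-d_z^2)_+^4, \qquad \Phi = \int_N \varphi_z \, dA(z), \qquad V_z = \frac{V \, \varphi_z}{\Phi}.\]
Then $\Phi$ is smooth and positive, and $V = \int_N V_z \, dA(z)$.

\begin{lemma}
\label{normalization}
We have $\Phi \geq C^{-1} r^{10}$ and $|\nabla^2 \log \Phi| \leq C \rho^{-2}$.
\end{lemma}

\textbf{Proof.}
Fix a point $o \in N$, and write $z = \exp_o(\xi)$ with $|\xi| \leq r$. By the comparison theorems, $dA(z) = (1+O(\rho^{-2} r^2)) \, d\xi$. At the point $o$, we have $\nabla d_z^2 = -2\xi$ and $\nabla^2 d_z^2 = 2h + O(\rho^{-2} r^2)$. The lower bound for $\Phi$ is now clear. We differentiate $\Phi$ under the integral sign. In the Euclidean plane, $\Phi$ is constant, so only the error terms contribute. This gives $|\nabla \Phi| \leq C \rho^{-2} r^{11}$ and $|\nabla^2 \Phi| \leq C \rho^{-2} r^{10}$, and the lemma follows. \\

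If $\theta$ is small, the ball $\{d_z \leq r\}$ is a convex disk, and $h \leq \nabla^2 d_z^2 \leq 3h$ on it. By Lemma \ref{normalization},
\[\nabla^2 \log V_z \leq (-4r^{-2} + C \rho^{-2}) \, h \leq -3r^{-2} \, h\]
in its interior. Hence $V_z$ is a bump function, and $-\Delta \log V_z > |K_h|$. Moreover,
\[-\Delta \log V_z - K_h \leq C \, r^2 \, (r^2-d_z^2)^{-2}.\]
Theorem \ref{local.inequality} therefore gives
\[E(V_z) \geq -C \, r^{-7} \int_N V \, (r^2-d_z^2)_+ \, dA.\]
Integrating over $z$, we obtain $E(V) \geq -C \, r^{-3} \int_N V \, dA$. This establishes Theorem \ref{lower.bound}.

\section{Proof of Theorem \ref{penrose}}

Fix a number $r_0 > \frac{1}{\sqrt{3}}$, and put
\[m = \frac{r_0^3-r_0}{2}, \qquad \beta = \frac{3r_0^2-1}{2r_0} > 0.\]
We will show that
\begin{equation}
\label{goal}
\int_N \Theta \, dA_h \geq \beta A - (r_0+m) \, |N|.
\end{equation}
If $A > \frac{1}{3} |N|$, we choose $r_0$ so that $A = r_0^2 \, |N|$, and the right hand side equals $(r_0^3-r_0) \, |N|$. Otherwise, we let $r_0 \to \frac{1}{\sqrt{3}}$. In either case, Theorem \ref{penrose} follows from (\ref{goal}).

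\subsection{The Kottler potential} We have $r_0^3+m = r_0+3m = r_0^2 \beta > 0$. For $t>r_0$, we may therefore define
\[U(t) = \Big ( t^2-1-\frac{2m}{t} \Big )^{\frac{1}{2}}, \qquad \sigma(t) = \frac{1}{t} - \frac{U'(t)}{U(t)} = -\frac{t+3m}{t^2 \, U(t)^2} < 0.\]

\begin{lemma}
\label{kottler}
We have $U'>1$ and
\begin{equation}
\label{kottler.identities}
U \, (2U'\sigma+U'') = -3 \, (U'^2-1), \qquad U^2 \, (\sigma^2+\sigma') = 3 \, (U'^2-1).
\end{equation}
As $t \to r_0$, we have $U^2 = O(t-r_0)$, $-\sigma U^2 = \beta + O(t-r_0)$, and $U^2 \, (U'^2-1) \to \beta^2$.
\end{lemma}

\textbf{Proof.}
Since $UU' = t+m \, t^{-2} > 0$, we have $U^2 \, (U'^2-1) = 1+4m \, t^{-1} + m^2 \, t^{-4}$. This function is at least $1$ if $m \geq 0$, is increasing if $m<0$, and equals $\beta^2$ at $t=r_0$. Hence $U'>1$. Both identities in (\ref{kottler.identities}) reduce to $UU'' + U'^2 + 2t^{-1} \, UU' = 3$, which follows from the formula for $UU'$. The remaining statements are immediate. \\

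\subsection{A boundary value problem on the double} We use five parameters $\delta$, $\varepsilon$, $t_0$, $\varepsilon'$, $\eta$, chosen in this order. Here $t_0 \in (r_0,r_0+\delta)$, and the other four are small and positive. Constants $C$ do not depend on the parameters. We write $o(1)$ for a term which tends to $0$ as $\eta \to 0$, the other parameters being fixed.

We double $M$ along $S$ and smooth the metric as in \cite{Miao}. Near $S$, write $g = d\tau^2 + g_\tau$ with $\tau \geq 0$. On the double, we use the metric $d\tau^2 + g_{\vartheta(\tau)}$. Here $\vartheta$ is a smooth even function with $\vartheta(\tau) = |\tau|$ for $|\tau| \geq \eta$, $\vartheta \geq 0$, and $0 \leq \vartheta'' \leq C \eta^{-1}$. The scalar curvature of this metric is $-\vartheta'' \, (\tr_{g_\tau} \partial_\tau g_\tau) \circ \vartheta + O(1)$. Since $S$ has nonnegative mean curvature, $\tr_{g_\tau} \partial_\tau g_\tau \leq C \tau$. Thus $R \geq -C$ on the strip $\{|\tau| \leq \eta\}$, and $R \geq -6$ elsewhere.

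Let $\Omega$ be the part of the double between the surface $\Sigma_+ = \{x=\varepsilon\}$ in the original end and the surface $\Sigma_- = \{x=\varepsilon'\}$ in the reflected end. Then $\Omega$ is diffeomorphic to $N \times [0,1]$ with finitely many balls removed. The union $\Gamma$ of the boundary spheres has nonnegative mean curvature. We solve
\begin{equation}
\label{pde}
\Delta u = \Psi \, w, \qquad \Psi = 3U'(u) + 2\sigma(u) \, w, \qquad w = |\nabla u|,
\end{equation}
with $u = \varepsilon^{-1}$ on $\Sigma_+$, $u=t_0$ on $\Sigma_-$, and $\partial_n u = 0$ on $\Gamma$. In terms of the function
\[\tilde{u} = \int_{t_0}^u t^{-2} \, U(t)^2 \, dt,\]
the equation reads $\Delta \tilde{u} = 3U'(u) \, |\nabla \tilde{u}|$. As in Lemma \ref{existence.of.u}, the maximum principle and the Leray-Schauder theorem give a solution $u \in W^{3,4}(\Omega)$, and $t_0 < u < \varepsilon^{-1}$ away from $\Sigma_\pm$. By Hopf's lemma, $w>0$ on $\Sigma_\pm$.

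The function $\tilde{u}$ is subharmonic, and it is bounded independently of $\varepsilon'$ and $\eta$. This has two consequences. First, the Dirichlet energy of $\tilde{u}$ near $S$ is bounded independently of $\eta$, so
\begin{equation}
\label{strip}
\int_{\{|\tau| \leq \eta\}} w = o(1).
\end{equation}
Second, $x$ is superharmonic on a fixed collar $\{x \leq x_1\}$ in the reflected end. Hence $\tilde{u} \leq (\sup \tilde{u}) \, \frac{x-\varepsilon'}{x_1-\varepsilon'}$ on that collar. Since $|\nabla x| = x$, we can choose $\varepsilon'$ so small that
\begin{equation}
\label{small.gradient}
2U'(t_0) + \sigma(t_0) \, w \geq 0 \quad \text{on $\Sigma_-$.}
\end{equation}

\begin{lemma}
\label{level.sets}
If $t \in (t_0,\varepsilon^{-1})$ is regular, then $\Sigma_t = u^{-1}(t)$ satisfies $2\pi \chi(\Sigma_t) \leq -|N|$ and $|\Sigma_t| \geq A-o(1)$.
\end{lemma}

\textbf{Proof.}
We close up the boundary circles of $\Sigma_t$ by disjoint disks in the removed balls. Every closed connected surface in $N \times (0,1)$ separates, so each component of $\Sigma_t$ separates $\Omega$. By the maximum principle and Hopf's lemma, every component of $\{u>t\}$ contains $\Sigma_+$, and every component of $\{u<t\}$ contains $\Sigma_-$. Hence $\Sigma_t$ is connected and separates $\Sigma_+$ from $\Sigma_-$. The closed-up surface projects to $N$ with degree $\pm 1$, so its genus is at least that of $N$. This gives $2\pi \chi(\Sigma_t) \leq 2\pi \chi(N) = -|N|$. Finally, the folding map from the double to $M$ is $(1+C\eta)$-Lipschitz, and it takes $\Sigma_t$ to a relative cycle homologous to $S$. \\

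\subsection{A monotonicity formula} Let $H$ now denote the mean curvature of $\Sigma_t$ with respect to $\nu = w^{-1} \nabla u$. For regular $t$, and also for $t=t_0$ and $t=\varepsilon^{-1}$, we define
\begin{align*}
\mathcal{M}(t) &= \int_{\Sigma_t} (2U' + \sigma w - H) \, w - |N| \, t, \\
\mathcal{Q}(t) &= \int_{\Sigma_t} \Big ( \frac{3}{4} \, (H-2U'-2\sigma w)^2 + 3 \, (U'^2-1) \, \Big ( 1-\frac{w}{U} \Big )^2 \Big ).
\end{align*}
By Lemma \ref{kottler}, $\mathcal{Q} \geq 0$.

\begin{proposition}
\label{monotonicity}
If $t_1<t_2$ are two such values, then
\[\mathcal{M}(t_2) - \mathcal{M}(t_1) \geq \int_{t_1}^{t_2} \mathcal{Q}(t) \, dt - o(1).\]
The error term is independent of $t_1$ and $t_2$.
\end{proposition}

\textbf{Proof.}
Put $\Lambda = U'(u) + \sigma(u) \, w$ and $G = \Lambda+U'(u)$, so that $\Psi = 2\Lambda+U'(u)$. We consider the vector field
\[Z = \nabla w - \Psi \, \nabla u + G \, \nabla u.\]
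By (\ref{pde}), $\partial_\nu w = \nabla^2 u(\nu,\nu) = (\Psi-H) \, w$. Consequently, $\langle Z,\nu \rangle = (G-H) \, w$, which is the integrand in $\mathcal{M}$. The restriction of $\nabla^2 u$ to $\Sigma_t$ has trace $Hw$, so
\[\frac{|\nabla^2 u|^2 - (\Delta u)^2}{2w^2} \geq \frac{1}{2} \, \Big ( (\Psi-H)^2 + \frac{1}{2} \, H^2 - \Psi^2 \Big ) = \frac{3}{4} \, H^2 - \Psi H.\]
Moreover,
\[w^{-1} \dv(G \, \nabla u) = G \, \Psi + 2U'' \, w + \sigma' \, w^2 + \sigma w \, (\Psi-H).\]
We insert both formulas into (\ref{bochner}) and use $\Psi+\sigma w = 3\Lambda$ and $G+\sigma w = 2\Lambda$. This gives
\[w^{-1} \dv Z \geq \frac{3}{4} \, (H-2\Lambda)^2 + P + \frac{R+6}{2} - K_t,\]
where
\begin{align*}
P &= \Lambda^2 + 2\Lambda U' - 3 + 2U'' \, w + \sigma' \, w^2 \\
&= 3 \, (U'^2-1) + 2 \, (2U'\sigma+U'') \, w + (\sigma^2+\sigma') \, w^2.
\end{align*}
By (\ref{kottler.identities}), $P = 3 \, (U'^2-1) \, (1-\frac{w}{U})^2$.

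We now apply Proposition \ref{integral.formula} on the region $\{t_1 \leq u \leq t_2\}$. The term $R+6$ contributes at least $-o(1)$, by (\ref{strip}). The Gauss-Bonnet theorem and Lemma \ref{level.sets} give $-\int_{\Sigma_t} K_t \geq |N| + \int_{\partial \Sigma_t} \kappa$. Along $\Gamma$, we have $\partial_n u = 0$, and Proposition \ref{boundary.identity} gives
\[\langle Z,n \rangle = \partial_n w = \kappa \, w - H_\Gamma \, w \leq \kappa \, w.\]
By the coarea formula, the terms involving $\kappa$ cancel. The proposition follows. \\

\subsection{The behavior at the two ends}

\begin{lemma}
\label{ends}
We have $\mathcal{M}(t_0) \geq -|N| \, t_0$ and
\[\mathcal{M}(\varepsilon^{-1}) \leq \int_N (\Theta+m) \, dA_h + C\varepsilon.\]
\end{lemma}

\textbf{Proof.}
On $\Sigma_-$, the vector $\nu$ points away from infinity, so $H<0$. The first inequality thus follows from (\ref{small.gradient}). On $\Sigma_+$, we have
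\begin{align*}
U' &= 1+\tfrac{1}{2} \, \varepsilon^2+2m \, \varepsilon^3+O(\varepsilon^4), \\
H &= 2-\varepsilon^2-\Theta \, \varepsilon^3+O(\varepsilon^4), \\
-\sigma &= \varepsilon^3 \, (1+3m \, \varepsilon+O(\varepsilon^2)).
\end{align*}
Since $\sigma<0$, we can maximize over $w$. This yields
\[(2U'+\sigma w-H) \, w \leq \frac{(2U'-H)^2}{4 \, |\sigma|} = \varepsilon + (\Theta+m) \, \varepsilon^2 + O(\varepsilon^3).\]
The area element of $\Sigma_+$ is $\varepsilon^{-2} (1+O(\varepsilon^2)) \, dA_h$, and the second inequality follows. \\

For small $\eta$, Proposition \ref{monotonicity} and Lemma \ref{ends} imply $\int_{t_0}^{r_0+\delta} \mathcal{Q} \leq C_1$, where $C_1$ does not depend on the parameters. As $U^{-2}$ is not integrable at $r_0$, we can choose $t_0$ so that $\delta \int_{t_0}^{r_0+\delta} U^{-2} > C_1$. Then there is a regular value $t_1 \in (t_0,r_0+\delta)$ with
\begin{equation}
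\label{good.level}
U(t_1)^2 \, \mathcal{Q}(t_1) \leq \delta.
\end{equation}

\begin{lemma}
\label{horizon}
We have $\mathcal{M}(t_1) \geq \beta A - r_0 \, |N| - C \sqrt{\delta} - o(1)$.
\end{lemma}

\textbf{Proof.}
On $\Sigma_{t_1}$, put $z = w/U$ and $\phi = U \, (H-2U'-2\sigma w)$. Let $\|\cdot\|$ be the $L^2$-norm on $\Sigma_{t_1}$. By (\ref{good.level}) and Lemma \ref{kottler}, $\|\phi\| + \|1-z\| \leq C\sqrt{\delta}$. The integrand in $\mathcal{M}(t_1)$ equals $-\sigma U^2 z^2 - \phi z$. Hence,
\begin{align*}
\mathcal{M}(t_1) + |N| \, t_1
&\geq (\beta-C\delta) \, \|z\|^2 - C\sqrt{\delta} \, \|z\| \\
&\geq (\beta-C\sqrt{\delta}) \, \|z\|^2 - C\sqrt{\delta}.
\end{align*}
By Lemma \ref{level.sets}, $\|z\| \geq |\Sigma_{t_1}|^{\frac{1}{2}} - C\sqrt{\delta} \geq \sqrt{A} - C\sqrt{\delta} - o(1)$. This proves the lemma. \\

Finally, we apply Proposition \ref{monotonicity} between $t_1$ and $\varepsilon^{-1}$. In view of Lemmas \ref{ends} and \ref{horizon}, we obtain
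\[\int_N (\Theta+m) \, dA_h + C\varepsilon \geq \beta A - r_0 \, |N| - C\sqrt{\delta} - o(1).\]
We let $\eta \to 0$. Since $\varepsilon$ and $\delta$ are arbitrarily small, (\ref{goal}) follows, and with it Theorem \ref{penrose}.

\appendix

\section{Stern's integral formula}

In both appendices, $\Omega$ is a compact three-manifold with smooth boundary, and $u \in W^{3,4}(\Omega) \subset C^2(\Omega)$ solves $\Delta u = \Psi \, w$, where $w = |\nabla u|$ and $\Psi$ is Lipschitz. The regular values of $u$ form an open set of full measure, by Sard's theorem for Sobolev functions \cite{Figalli}. We assume that $u$ is smooth near each regular level set. In our applications, this follows from elliptic regularity.

\begin{proposition}[cf. D.~Stern \cite{Stern}; S.~Hirsch, D.~Kazaras, M.~Khuri \cite{Hirsch-Kazaras-Khuri}]
\label{integral.formula}
Near a regular level set, we have
\begin{equation}
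\label{bochner}
\dv(\nabla w - \Psi \, \nabla u) = \frac{|\nabla^2 u|^2 - (\Delta u)^2}{2w} + \Big ( \frac{R}{2} - K_t \Big ) \, w.
\end{equation}
Let $Y$ be a Lipschitz vector field which vanishes on $\{w=0\}$, and put $Z = \nabla w - \Psi \, \nabla u + Y$. Let $\Omega' = \{t_1 \leq u \leq t_2\}$, where each $t_i$ is regular or is the minimum or maximum of $u$. If $I_j$ is an increasing sequence of compact sets which exhausts the regular values in $(t_1,t_2)$, then
\[\int_{\partial \Omega' \cap \{w>0\}} \langle Z,n \rangle \geq \limsup_{j \to \infty} \int_{I_j} \bigg ( \int_{\Sigma_t} w^{-1} \dv Z \bigg ) \, dt.\]
\end{proposition}

\textbf{Proof.}
Write $u_{\nu\nu} = \nabla^2 u(\nu,\nu)$. The Bochner formula and the Gauss equation for $\Sigma_t$ give
\begin{align*}
w \, \Delta w &= |\nabla^2 u|^2 - |\nabla w|^2 + \text{\rm Ric}(\nabla u,\nabla u) + \langle \nabla u,\nabla \Delta u \rangle, \\
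2 \, \text{\rm Ric}(\nabla u,\nabla u) &= (R-2K_t) \, w^2 + (\Delta u)^2 - 2 \, u_{\nu\nu} \, \Delta u + 2 \, |\nabla w|^2 - |\nabla^2 u|^2.
\end{align*}
Since $\Psi \, \nabla u = \Delta u \cdot \nu$, we also have
\[w \dv(\Psi \, \nabla u) = \langle \nabla u,\nabla \Delta u \rangle + (\Delta u)^2 - u_{\nu\nu} \, \Delta u.\]
These three identities imply (\ref{bochner}).

For $\delta>0$, let $w_\delta = (w^2+\delta)^{\frac{1}{2}}$. By the Bochner formula, $\Delta w_\delta \geq -C \, (w+|\nabla w|)$ almost everywhere, with $C$ independent of $\delta$. We integrate $\Delta w_\delta$ over $\Omega'$ and let $\delta \to 0$. Since $|\nabla w_\delta| \leq |\nabla^2 u|$ is bounded, we obtain
\[\int_{\partial \Omega' \cap \{w>0\}} \partial_n w \geq \int_{u^{-1}(I_j)} \Delta w - C \int_{\Omega' \setminus u^{-1}(I_j)} (w+|\nabla w|).\]
The divergence theorem applies directly to the Lipschitz vector field $Y - \Psi \, \nabla u$. Its divergence and $\nabla w$ are bounded, and both vanish almost everywhere on $\{w=0\}$. By the coarea formula, the volume of $(\Omega' \cap \{w>0\}) \setminus u^{-1}(I_j)$ tends to $0$. The assertion follows by letting $j \to \infty$. \\

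\section{An identity along the boundary}

Let $f = u|_{\partial \Omega}$, $p = \partial_n u$, and $s = |\nabla f|$, and let $H$ be the mean curvature of $\partial \Omega$. Where $s>0$, let $e = s^{-1} \nabla f$, and let $\kappa$ be the geodesic curvature of $\partial \Sigma_t$ in $\Sigma_t$. Related boundary terms appear in the work of Alaee-Khuri-Yau \cite{Alaee-Khuri-Yau}.

\begin{proposition}
\label{boundary.identity}
Where $f$ is locally constant and $w>0$, we have $\partial_n w = \Psi p - Hw$. Where $s>0$, the function $\kappa \, s$ is bounded, and
\[\partial_n w - \kappa \, s = \Psi p - Hw + \frac{s \, \nabla_e p - p \, \nabla_e s}{w}.\]
\end{proposition}

\textbf{Proof.}
We have $\nabla^2 u(n,n) = \Psi w - \Delta f - Hp$, which gives the first statement. Now suppose that $s>0$. Let $\text{\rm II}$ be the second fundamental form of $\partial \Omega$, and let $e'$ be a unit tangent vector to the level curve of $f$. Since $\nabla u = p \, n + s \, e$,
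\[w \, \partial_n w = p \, (\Psi w - \Delta f - Hp) + s \, \big ( \nabla_e p - s \, \text{\rm II}(e,e) \big ).\]
The level curve has curvature vector $k \, e - \text{\rm II}(e',e') \, n$, where $sk = \nabla_e s - \Delta f$. The outward conormal of $\Sigma_t$ is $w^{-1} (s \, n - p \, e)$. Therefore,
\[w \, \kappa \, s = p \, (\nabla_e s - \Delta f) + s^2 \, \text{\rm II}(e',e').\]
This shows that $\kappa \, s$ is bounded. Subtracting the last two identities gives the formula.

\end{document}
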